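\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\makeatletter
\def\blfootnote{\gdef\@thefnmark{}\@footnotetext}
\makeatother

\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{cora}{Corollary A}
\newtheorem*{corb}{Corollary B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[Simple groups are expanders with two generators]{Finite and compact simple groups are expanders with two generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $\varepsilon>0$ such that every nonabelian finite simple group has a pair of generators with spectral gap at least $\varepsilon$. This lowers the number of generators in the theorem of Kassabov, Lubotzky and Nikolov to its least possible value. For alternating and classical groups of large rank one generator is an involution, which gives trivalent Cayley expanders. We also show that every compact simple Lie group contains two elements whose spectral gap, taken over all nontrivial irreducible representations, is bounded below independently of the group.
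\end{abstract}

\maketitle
\blfootnote{\textit{Mathematics Subject Classification}: 20D06, 20F05, 05C48, 22C05}
\blfootnote{\textit{Keywords}: Finite simple groups, compact Lie groups, generating sets, expanders, spectral gap, commutators}

\section{Introduction}

Let $G$ be a compact group, possibly finite, and let $S$ be a finite family of elements of $G$. The \textit{spectral gap} of $S$ is
\[
\lambda(G,S)=\inf_{\pi,v}\ \sum_{s\in S}\|\pi(s)v-v\|^2,
\]
where $\pi$ runs over the nontrivial irreducible unitary representations of $G$ and $v$ over the unit vectors of $\pi$. If it is positive, then $S$ generates a dense subgroup. For finite $G$ it is the second smallest eigenvalue of the Laplacian of the Cayley graph. Thus Cayley graphs of bounded degree form a family of expanders exactly when their gaps are bounded away from zero.

Every finite simple group is generated by two elements~\cite{st,ag}. The nonabelian ones are also uniform expanders with respect to some bounded number $k$ of generators. This was conjectured by Babai, Kantor and Lubotzky~\cite{bkl} and proved by Kassabov, Lubotzky and Nikolov~\cite{kln,ka1,ka2}, with the Suzuki groups added in~\cite{bgt}. The value of $k$ given by the proof is far larger than two.

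We study whether both properties can be had at once, that is, whether $k=2$ is possible. This is the weakest form of the well-known problem of whether random pairs in finite simple groups expand (see~\cite{lu}). Breuillard, Green, Guralnick and Tao~\cite{bggt} solved that problem in bounded rank, with a gap depending on the rank. In unbounded rank, Caprace and Kassabov~\cite{ck} found expanding Cayley graphs of degree four for the alternating groups of degree $p^7-1$, where $p$ is an odd prime. Kantor~\cite{kan} found trivalent Cayley graphs of $\mathrm{PSL}_n(q)$, $n\geq10$, with the weaker property of logarithmic diameter. To our knowledge the general case has remained open. By adapting a method of Altun\"oz, Pamuk and Y{\i}ld{\i}z~\cite{apy} for mapping class groups, we settle it (see Theorem~\ref{tfinite}):

\begin{thma}
There is $\varepsilon>0$ such that every nonabelian finite simple group has a pair of generators with spectral gap at least $\varepsilon$. For alternating groups of sufficiently large degree and classical groups of sufficiently large rank, one of the two generators can be taken to be an involution.
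\end{thma}

An involution contributes only one edge at each vertex of a Cayley graph. So in large rank we reach the smallest degree that a family of expanders can have:

\begin{cora}
The alternating groups of sufficiently large degree and the finite simple classical groups of sufficiently large rank, over all finite fields, have trivalent Cayley graphs which form a single family of expanders.
\end{cora}

The same question makes sense for \textit{compact simple Lie groups}, by which we mean compact connected Lie groups with simple Lie algebra. Finite sets with positive gap were first found in connection with the Ruziewicz problem, by Margulis~\cite{ma}, Sullivan~\cite{su} and Drinfeld~\cite{dr}. Bourgain and Gamburd~\cite{bg} and Benoist and de Saxc\'e~\cite{bds} showed that algebraic generators of a dense subgroup always have positive gap, but their bounds depend on the group. Bounds independent of $n$ are known for random elements of $\mathrm{U}(n)$ in a restricted range of representations~\cite{mds}. They are also known in all representations for certain continuous measures on $\SU(2^a)$, by Baer and Haah~\cite{bh}. We obtain such a bound with two elements, for all groups and all representations (see Theorem~\ref{tlie}):

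\begin{thmb}
There is $\varepsilon>0$ such that every compact simple Lie group contains a pair of elements with spectral gap at least $\varepsilon$.
\end{thmb}

Two special cases are a dimension-free form of the solution of the Ruziewicz problem, and tensor product expanders of all orders from two unitaries:

\begin{corb}
Let $\varepsilon$ be as in Theorem B and let $n\geq2$.
\begin{enumerate}
\item There are two rotations $g_1,g_2$ of the sphere $S^n$ such that, for the uniform probability measure $\nu$ and every measurable set $A$,
\[
\nu(g_1A\,\triangle\, A)+\nu(g_2A\,\triangle\, A)\geq\varepsilon\,\nu(A)(1-\nu(A)).
\]
\item There are $g_1,g_2\in\SU(n)$ such that the measure $\mu=\frac12\delta_1+\frac18\sum_{i}(\delta_{g_i}+\delta_{g_i^{-1}})$ satisfies, for every $t\geq1$,
\[
\Big\|\int g^{\otimes t}\otimes\bar g^{\otimes t}\,d\mu(g)-\int_{\SU(n)} g^{\otimes t}\otimes\bar g^{\otimes t}\,dg\Big\|\leq1-\frac{\varepsilon}{8}.
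\]
\end{enumerate}
\end{corb}

In~\cite{apy}, which builds on Baykur and Korkmaz~\cite{bk}, the twist subgroup of a nonorientable surface is generated by a rotation and one product of commuting Dehn twists. The twists are spaced so that the product and a suitable rotated copy of it interact in only one place, and this allows the factors to be separated. Spacing arguments of this kind go back to B.~H.~Neumann and H.~Neumann~\cite{nn}. We apply the idea with a rotation that moves a bounded number of very large blocks. The factors are then separated by words of bounded length, so a spectral gap survives the process.

Our constants are extremely small, and we prove nothing about random pairs.

\section{Background and Results on Spectral Gaps and Classical Groups}\label{S2}

All representations are unitary and continuous, and $[a,b]=aba^{-1}b^{-1}$. Families may contain repeated elements and can be padded with the identity. A representation of a compact group $G$ is a direct sum of irreducible ones. Hence every vector $v$ satisfies
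\begin{equation}\label{egap}
\sum_{s\in S}\|\pi(s)v-v\|^2\geq\lambda(G,S)\,\|v-v^G\|^2,
\end{equation}
where $v^G$ is the projection of $v$ to the invariant vectors.

Given $\pi$ and $v$, put $d(g)=\|\pi(g)v-v\|$, and $d(A)=\sup_{g\in A}d(g)$ for $A\subset G$. We will use the following two properties without comment.
\begin{itemize}
\item \textbf{Products:} $d(gh)\leq d(g)+d(h)$ and $d(g^{-1})=d(g)$. So a word of length $\ell$ in $S$ has $d\leq\ell\,d(S)$.
\item \textbf{Conjugation:} $d(gAg^{-1})\leq d(A)+2d(g)$.
\end{itemize}

\begin{lemma}\label{lcontrol}
Let $G$ be a compact group and $S$ a family of $k$ elements of $G$.
\begin{enumerate}
\item If $S$ lies in a closed subgroup $K$ and $\lambda(K,S)\geq\lambda>0$, then $d(K)\leq2\sqrt{k/\lambda}\;d(S)$ for all $\pi$ and $v$.
\item If $d(G)\leq C\,d(S)$ for all $\pi$ and $v$, then $\lambda(G,S)\geq C^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
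For (1), we have $d(K)\leq2\|v-v^K\|$, and $\lambda\|v-v^K\|^2\leq k\,d(S)^2$ by~\eqref{egap}. For (2), let $\pi$ be irreducible and nontrivial. The average of $\pi(g)v$ over $G$ is zero, so $\|v\|\leq d(G)\leq C\,d(S)$.
\end{proof}

The next lemma is a form of Serre's argument on central extensions (see~\cite[Section 1.7]{bhv}).

\begin{lemma}\label{lcentre}
Let $G$ be a perfect compact group, $Z$ a closed central subgroup, and $\bar S$ the image in $G/Z$ of a finite family $S$. Then
\[
\tfrac18\lambda(G/Z,\bar S)\leq\lambda(G,S)\leq\lambda(G/Z,\bar S).
\]
\end{lemma}
\begin{proof}
The second inequality is clear. Let $\pi$ be a nontrivial irreducible representation of $G$. Its dimension $r$ is at least $2$, since $G$ is perfect. Let $G$ act by conjugation on the operators on $\pi$, with the Hilbert--Schmidt norm. By Schur's lemma, $Z$ acts trivially and the invariant operators are the scalars. For a unit vector $v$, the projection $p=vv^*$ has squared distance $1-1/r\geq1/2$ from the scalars. Also $\|\pi(s)p\pi(s)^{-1}-p\|\leq2\|\pi(s)v-v\|$. Now apply~\eqref{egap} to $G/Z$ and the vector $p$.
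\end{proof}

We will use the following four results.

\begin{theorem}[\cite{kln,ka1,ka2}]\label{tkln}
There are $k_0$ and $\lambda_0>0$ such that every simple alternating group and every finite simple classical group contains a family of $k_0$ elements with spectral gap at least $\lambda_0$.
\end{theorem}

\begin{theorem}[\cite{bggt}]\label{tbggt}
For every $r$ there is $\varepsilon_r>0$ with the following property. In a finite simple group of Lie type of rank at most $r$, the proportion of pairs with spectral gap at least $\varepsilon_r$ tends to $1$ as the order of the group tends to infinity.
\end{theorem}

\begin{theorem}[\cite{bds}]\label{tbds}
Let $G$ be a compact simple Lie group and $S$ a finite family generating a dense subgroup. Suppose that in some basis of the Lie algebra the matrices $\mathrm{Ad}(s)$, $s\in S$, have algebraic entries. Then $\lambda(G,S)>0$.
\end{theorem}

\begin{theorem}[\cite{lost,go}]\label{tore}
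In a nonabelian finite simple group, and in a compact simple Lie group, every element is a commutator.
\end{theorem}

Every compact simple Lie group $G$ contains a \textit{pair} to which Theorem~\ref{tbds} applies. Indeed, the pairs generating a dense subgroup form a nonempty open set~\cite{fi}. In a basis with rational structure constants, $\mathrm{Ad}(G)$ is the identity component of the real points of an algebraic group over $\mathbb{Q}$, so the elements with algebraic entries are dense.

We now fix a common language for the groups of large rank. A \textit{space} $V$, with its group $G(V)$, is one of the following.
\begin{enumerate}
\item[(a)] A finite set, with its alternating group. Here dimension means cardinality and $\oplus$ means disjoint union.
\item[(b)] A vector space over a finite field, with the group $\SL(V)$.
\item[(c)] A vector space over a finite field with a nondegenerate alternating, hermitian or quadratic form, with the group $\Sp(V)$, $\SU(V)$ or $\Omega(V)$. For a quadratic form we require the polar form to be nondegenerate.
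\item[(d)] A real, complex or quaternionic vector space with a positive definite hermitian form, with the group $\SO(V)$, $\SU(V)$ or $\Sp(V)$.
\end{enumerate}
In types (c) and (d) all direct sums are orthogonal. Let $I(V)$ be the full automorphism group of $V$. When a decomposition $V=A\oplus B$ is given, we view $I(A)$ and $G(A)$ as subgroups of $I(V)$ acting trivially on $B$. We call a space \textit{split} if it has type (a), (b) or (d), or is a sum of hyperbolic planes. The following facts are standard (see~\cite{ta} for the finite classical groups).

\begin{enumerate}
\item[(F1)] $G(V)$ is the kernel of a homomorphism $\varphi$ from $I(V)$ to an abelian group. It is given by the sign, the determinant, the determinant and spinor norm, or the Dickson invariant, and is trivial in the symplectic cases. If $V=A\oplus B$, then $G(V)\cap I(A)=G(A)$. If moreover $\dim A\geq2$, then $\varphi(I(A))=\varphi(I(V))$.
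\item[(F2)] If $\dim V\geq7$, then $G(V)$ is perfect and is simple modulo its centre. All alternating groups, finite simple classical groups and adjoint compact classical groups of large degree or rank arise in this way.
\item[(F3)] In types (c) and (d), every isometric embedding of a subspace of $V$ into $V$ extends to an element of $I(V)$ (Witt's theorem). A subspace $X$, degenerate or not, embeds isometrically in every split space of the same kind of dimension at least $2\dim X$.
\end{enumerate}

We end the section with a product decomposition, in the spirit of~\cite{ni}.

\begin{lemma}\label{lthree}
Let $V=A\oplus B\oplus C$, where $B$ is split and $\dim B\geq\max\{2,2\dim A\}$. Then
\[
G(V)=G(B\oplus C)\,G(A\oplus B)\,G(B\oplus C).
\]
\end{lemma}
\begin{proof}
Let $g\in G(V)$. We first find $h_1\in I(B\oplus C)$ such that $g_1=h_1g$ satisfies
\begin{equation}\label{efirst}
g_1(A)\subset A\oplus B,\quad\text{and in type (b) also}\quad g_1(B\oplus C)\supset C.
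\end{equation}
Let $X$ be the projection of $g(A)$ to $B\oplus C$; in type (a), let $X=g(A)\setminus A$. Then $\dim X\leq\dim A$. In types (a), (c) and (d), choose $h_1$ with $h_1(X)\subset B$, using (F3) for the last two.

In type (b), the subspace $(B\oplus C)\cap g(B\oplus C)$ has dimension at least $\dim B+\dim C-\dim A\geq\dim C+\dim X$. So it contains a subspace $C'$ with $\dim C'=\dim C$ and $C'\cap X=0$. Write $B\oplus C=B'\oplus C'$ with $X\subset B'$, and let $h_1$ take $B'$ to $B$ and $C'$ to $C$. Then~\eqref{efirst} holds.

Multiplying $h_1$ on the left by an element of $I(B)$ preserves~\eqref{efirst}. So by (F1) we may assume that $h_1\in G(B\oplus C)$.

Next we find $h_2\in I(A\oplus B)$ such that $h_2g_1$ fixes $A$ pointwise and preserves $B\oplus C$. In types (a), (c) and (d), any extension of $g_1^{-1}\colon g_1(A)\to A$ to $A\oplus B$ will do. In type (b), put $B''=g_1(B\oplus C)\cap(A\oplus B)$. By~\eqref{efirst},
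\[
A\oplus B=g_1(A)\oplus B''\quad\text{and}\quad g_1(B\oplus C)=B''\oplus C.
\]
So we let $h_2$ agree with $g_1^{-1}$ on $g_1(A)$ and take $B''$ to $B$. As before, we may assume that $h_2\in G(A\oplus B)$. Then $h_2h_1g$ lies in $G(V)\cap I(B\oplus C)=G(B\oplus C)$, which proves the lemma.
\end{proof}

\section{An expanding pair for $G(V)$}\label{S3}

A \textit{block decomposition of length} $L$ is a decomposition
\[
V=V_1\oplus\cdots\oplus V_L\oplus Y
\]
in which the $V_i$ are isomorphic split spaces of dimension at least $2$, and $V_1=Y'\oplus V_1'$ with $Y'$ isomorphic to $Y$. We assume $L\geq12$ and put $W=V_1\oplus V_2\oplus V_3\oplus V_4$.

We first define the rotation. Let $c\in I(V)$ fix $Y$ and take $V_i$ to $V_{i+1}$, with indices modulo $L$. Let $e\in I(V)$ interchange $Y$ and $Y'$ and fix $V_1'\oplus V_2\oplus\cdots\oplus V_L$ pointwise. By (F1) there is $h\in I(V_L)$ such that $T=ech$ belongs to $G(V)$. Then
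\[
T(V_i)=V_{i+1}\ \ (i<L),\qquad T(V_L)=V_1'\oplus Y,\qquad T(Y)=Y'.
\]
This has two consequences.
\begin{itemize}
\item[(T1)] If $X$ is a sum of some of $V_1,\ldots,V_{L-1}$, then $T\,G(X)\,T^{-1}=G(T(X))$.
\item[(T2)] $T\,G(Y\oplus V_1\oplus V_2\oplus V_3)\,T^{-1}=G(Y'\oplus V_2\oplus V_3\oplus V_4)\subset G(W)$.
\end{itemize}
For $k\geq1$, put $L_k=12(2^{2k+3}+1)$.

\begin{proposition}\label{ppack}
Let $V$ have a block decomposition of length $L\geq L_k$. Suppose that there are $a_j,b_j\in G(W)$, $j=1,\ldots,k$, such that the commutators $[a_j,b_j]$ have spectral gap at least $\lambda>0$ in $G(W)$. Then there is a noncentral involution $x\in G(V)$ with
\[
\lambda\big(G(V),\{T,x\}\big)\geq\frac{\lambda}{36\,kL^24^L}.
\]
\end{proposition}
\begin{proof}
We first express the commutators through involutions, by the usual displacement trick (see~\cite{bip}). Let $U=V_1\oplus\cdots\oplus V_{12}=W\oplus T^4W\oplus T^8W$. Let $\sigma$ be the involution that acts as $T^4$ on $W$, as $T^{-4}$ on $T^4W$, and trivially on the other summands. It is a product of four interchanges of two blocks, and these are conjugate under powers of $T$. Hence $\varphi(\sigma)=1$, that is, $\sigma\in G(U)$. In the same way, let $\tau\in G(U)$ interchange $W$ and $T^8W$.

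Put $\sigma_j=a_j\sigma a_j^{-1}$ and $\tau_j=b_j\tau b_j^{-1}$. Then
\[
\sigma_j\sigma=a_j\,(\sigma a_j^{-1}\sigma)\quad\text{and}\quad\tau_j\tau=b_j\,(\tau b_j^{-1}\tau),
\]
where the factors in parentheses lie in $G(T^4W)$ and $G(T^8W)$, respectively. Therefore
\begin{equation}\label{ecomm}
[\sigma_j\sigma,\tau_j\tau]=[a_j,b_j].
\end{equation}
Let $u_1,\ldots,u_n\in G(U)$, with $n=2k+2$, be the involutions $\sigma,\tau,\sigma_1,\tau_1,\ldots,\sigma_k,\tau_k$.

Now we combine them into one element. Put $R=T^{12}$ and $M=2^n$, so that $L\geq12(2M+1)$. For $0\leq p\leq2M$, let
\[
U_p=V_{12p+1}\oplus\cdots\oplus V_{12p+12}.
\]
The groups $G(U_p)$ commute with one another, and $G(U_p)=R^pG(U)R^{-p}$ by (T1). Define
\[
x:=\prod_{l=1}^{n}R^{2^l}u_lR^{-2^l}.
\]
The factors are involutions in distinct groups $G(U_p)$, so $x$ is an involution. It does not preserve every block, so it is not central.

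To separate the factors, consider for $i=1,\ldots,n$ the rotated copy
\[
x_i:=R^{M-2^i}xR^{-(M-2^i)}=(R^Mu_iR^{-M})\,r_i.
\]
Here $r_i$ is a product of elements of the groups $G(U_{M+2^l-2^i})$ with $l\neq i$. The differences $2^l-2^i$ with $l\neq i$ are nonzero and smaller than $M$ in absolute value, and they are distinct for distinct ordered pairs $(l,i)$. Hence $r_1,\ldots,r_n$ commute with each other and with $G(U_M)$. They therefore cancel in commutators, and for all indices $i_1,\ldots,i_4$ we get
\[
R^{-M}[x_{i_1}x_{i_2},x_{i_3}x_{i_4}]R^M=[u_{i_1}u_{i_2},u_{i_3}u_{i_4}].
\]
Each $x_i$ is a word of length at most $24M$ in $T$ and $x$. So the left side has length at most $9\cdot24M\leq9L$. By~\eqref{ecomm}, every $[a_j,b_j]$ is a word of length at most $9L$ in $T$ and $x$.

It remains to estimate the gap. Fix a representation of $G(V)$ and a vector in it, and put $D=d(\{T,x\})$. By Lemma~\ref{lcontrol}(1),
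\[
d(G(W))\leq18L\sqrt{k/\lambda}\;D.
\]
Put $E=22L\sqrt{k/\lambda}\;D$. Since $\lambda\leq4k$, we have $d(G(W))+2LD\leq E$. So (T1) and (T2) give
\[
d\big(G(V_i\oplus\cdots\oplus V_{i+3})\big)\leq E\quad(1\leq i\leq L-3),\qquad d\big(G(Y\oplus V_1\oplus V_2\oplus V_3)\big)\leq E.
\]
Let $G_j=G(V_1\oplus\cdots\oplus V_j)$. For $4\leq j<L$, Lemma~\ref{lthree} with $A=V_{j+1}$ and $B=V_{j-2}\oplus V_{j-1}\oplus V_j$ shows that $d(G_{j+1})\leq2d(G_j)+E$. Hence $d(G_L)\leq(2^{L-3}-1)E$. Applying Lemma~\ref{lthree} once more, with $A=Y$ and $B=V_1\oplus V_2\oplus V_3$, we obtain
\[
d(G(V))\leq2d(G_L)+E\leq2^{L-2}E\leq6L\,2^L\sqrt{k/\lambda}\;D.
\]
The result follows from Lemma~\ref{lcontrol}(2).
\end{proof}

The bound does not involve the dimension of the blocks or the field. This is what yields Theorem A.

\begin{theorem}\label{tfinite}
There is $\varepsilon>0$ such that every nonabelian finite simple group contains a pair $\{T,x\}$ with spectral gap at least $\varepsilon$. For alternating and classical groups of sufficiently large degree or rank, $x$ can be taken to be an involution.
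\end{theorem}
\begin{proof}
Let $k_0$ and $\lambda_0$ be as in Theorem~\ref{tkln}, and put $L=L_{k_0}$. There are two cases.

\medskip
\noindent\underline{Large rank}: Suppose the group is $G(V)$ modulo its centre, where $V$ has type (a), (b) or (c) and $\dim V\geq5L^2$. In type (c), $V$ is a sum of hyperbolic planes and a space of dimension at most $2$. So in each type we can write $V=V_1\oplus\cdots\oplus V_L\oplus Y$, where the $V_i$ are isomorphic split spaces of dimension at least $4L$ and $\dim Y\leq2L$. The space $Y$ is isomorphic to a summand of $V_1$; in type (c) this follows from (F3), since $Y$ is nondegenerate. Thus we have a block decomposition.

By (F2) and Theorem~\ref{tkln}, the quotient of $G(W)$ by its centre contains a family of $k_0$ elements with gap at least $\lambda_0$. By Theorem~\ref{tore}, these elements are images of commutators $[a_j,b_j]$ with $a_j,b_j\in G(W)$. By Lemma~\ref{lcentre}, these commutators have gap at least $\lambda_0/8$ in $G(W)$. Proposition~\ref{ppack} now gives a pair $\{T,x\}$ in $G(V)$ with gap at least $\lambda_0/(288k_0L^24^L)$. Its image in the simple quotient has at least the same gap, and the image of $x$ is an involution.

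\medskip
\noindent\underline{Bounded rank}: By the classification, the remaining groups are finitely many alternating and sporadic groups, together with groups of Lie type whose rank is bounded by an absolute constant $r$. By Theorem~\ref{tbggt}, all but finitely many of them contain a pair with gap at least $\varepsilon_r$. Each of the finitely many others has a generating pair~\cite{st,ag}, and a generating pair of a finite group has positive gap.

\medskip
We take $\varepsilon$ to be the least of these finitely many constants.
\end{proof}

For Corollary A, note that a nonabelian simple group is not cyclic or dihedral. So when $x$ is an involution, the elements $T$, $T^{-1}$ and $x$ are distinct and define a trivalent Cayley graph. Counting the edges labelled $x$ once rather than twice reduces the gap by a factor of at most two.

\section{Expanding pairs for compact Lie groups}\label{S4}

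To apply Proposition~\ref{ppack} in type (d), we need an analogue of Theorem~\ref{tkln}. It is enough to have one when the dimension is a power of two. We derive it from an estimate for random Pauli rotations. These were studied by Haah, Liu and Tan~\cite{hlt}, and a gap that is uniform over all representations is due to Baer and Haah~\cite{bh}. We claim no novelty for Lemma~\ref{lsu2} and Proposition~\ref{ppauli}, but include their short proofs, which use the method of Knabe~\cite{kn}.

\begin{lemma}\label{lsu2}
Consider a finite-dimensional representation of $\SU(2)$ and the three circle subgroups generated by the three Pauli matrices. Let $h_1,h_2,h_3$ be the orthogonal projections onto the orthogonal complements of their fixed spaces. Then $H=h_1+h_2+h_3$ satisfies $H^2\geq\frac54H$.
\end{lemma}
\begin{proof}
We may assume that the representation is irreducible. If it is trivial, then $H=0$. If its dimension is even, then the circles fix no nonzero vector and $H=3$.

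Otherwise it is the space of spherical harmonics of some degree $\ell\geq1$, and the circles act as the rotations about the coordinate axes. Each circle fixes one line, spanned by a unit zonal harmonic. The inner product of any two of these three harmonics is $\gamma=P_\ell(0)$, where $P_\ell$ is the Legendre polynomial. We have $\gamma=0$ for odd $\ell$, and $\gamma=(-1)^j\binom{2j}{j}4^{-j}$ for $\ell=2j$. Thus $-\frac12\leq\gamma\leq\frac38$.

The operator $3-H$ is the sum of the projections onto the three lines. Its norm is the largest eigenvalue of their Gram matrix, namely $\max\{1+2\gamma,1-\gamma\}\leq\frac74$. Hence $H\geq\frac54$.
\end{proof}

Let $N=2^a$, and let $\mathbb{C}^N$ have the orthonormal basis $e_\zeta$, $\zeta\in\F_2^a$. For a nonzero $z=(\xi,\eta)\in\F_2^a\times\F_2^a$, define
\[
Q_ze_\zeta=i^{\,\xi\cdot\eta}(-1)^{\eta\cdot\zeta}e_{\zeta+\xi},
\]
where the dot products are read in $\{0,1\}$. The $4^a-1$ matrices $Q_z$ are hermitian involutions and form a basis of the traceless hermitian matrices. Let $K_z=\{\exp(i\theta Q_z):\theta\in\mathbb{R}\}\subset\SU(N)$, and put $\omega(z,z')=\xi\cdot\eta'+\xi'\cdot\eta\in\F_2$.
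\begin{itemize}
\item If $\omega(z,z')=0$, then $Q_z$ and $Q_{z'}$ commute.
\item If $\omega(z,z')=1$, then they anticommute and $iQ_zQ_{z'}=\pm Q_{z+z'}$. So $K_z$, $K_{z'}$ and $K_{z+z'}$ are the three circles of Lemma~\ref{lsu2} in a copy of $\SU(2)$. We call $\{z,z',z+z'\}$ a \textit{triangle}.
\end{itemize}

\begin{proposition}\label{ppauli}
For every vector $v$ in a nontrivial irreducible representation of $\SU(N)$, we have $\|v\|\leq4\max_zd(K_z)$.
\end{proposition}
\begin{proof}
Let $h_z$ be the orthogonal projection onto the orthogonal complement of the fixed space of $K_z$, and let $H=\sum_zh_z$. The circles $K_z$ generate $\SU(N)$, so $H$ is positive definite. For a triangle $t$, put $H_t=\sum_{z\in t}h_z$.

If $\omega(z,z')=0$, then $h_z$ and $h_{z'}$ commute, so $h_zh_{z'}\geq0$. Every pair with $\omega(z,z')=1$ lies in exactly one triangle, and every $z$ lies in exactly $4^a/4$ triangles. Expanding the square and using Lemma~\ref{lsu2}, we get
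\[
H^2\geq H+\sum_t(H_t^2-H_t)\geq H+\frac14\sum_tH_t=\Big(1+\frac{4^a}{16}\Big)H.
\]
Hence $\sum_z\|h_zv\|^2\geq4^a\|v\|^2/16$, and so $\|h_zv\|\geq\|v\|/4$ for some $z$. Finally, $h_zv$ is the average of $v-\pi(g)v$ over $g\in K_z$, so $\|h_zv\|\leq d(K_z)$.
\end{proof}

We now replace the $4^a-1$ circles by a bounded number of elements.

\begin{proposition}\label{pbounded}
There are $k_1$ and $\lambda_1>0$ such that, for every $N=2^a$ with $a\geq3$, each of $\SU(N)$, $\SO(2N)$ and $\Sp(N)$ contains a family of $k_1$ elements with spectral gap at least $\lambda_1$.
\end{proposition}
\begin{proof}
\underline{$\SU(N)$}: Let $\Gamma=\SL_a(\F_2)$ act on $\mathbb{C}^N$ by $ge_\zeta=e_{g\zeta}$. Since $\Gamma$ is a nonabelian simple group, it lies in $\SU(N)$. We have
\[
gQ_{(\xi,\eta)}g^{-1}=Q_{(g\xi,\,(g^{-1})^{\mathsf T}\eta)}.
\]
The group $\Gamma$ has four orbits on nonzero pairs $(\xi,\eta)$. With $f_1,\ldots,f_a$ the standard basis of $\F_2^a$, they are represented by $(f_1,0)$, $(0,f_1)$, $(f_1,f_1)$ and $(f_1,f_2)$. The four corresponding circles lie in the subgroup $K=\SU(4)\otimes1$ acting on the first two coordinates of $\zeta$. Hence every $K_z$ lies in $gKg^{-1}$ for some $g\in\Gamma$.

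By Proposition~\ref{ppauli}, every vector in a nontrivial irreducible representation satisfies
\[
\|v\|\leq8d(\Gamma)+4d(K).
\]
Let $S$ consist of the $k_0$ elements of $\Gamma$ given by Theorem~\ref{tkln} and one fixed pair with positive gap in $K\cong\SU(4)$, which exists by Theorem~\ref{tbds}. By Lemma~\ref{lcontrol}(1), both $d(\Gamma)$ and $d(K)$ are at most an absolute constant times $d(S)$. So $\lambda(\SU(N),S)$ is bounded below independently of $N$.

\medskip
\noindent\underline{$\SO(2N)$ and $\Sp(N)$}: Let $G$ be one of these groups. It contains $\mathrm{U}(N)$ as a symmetric subgroup. By the Cartan decomposition~\cite[Chapter V, Section 6]{he}, we have $G=\mathrm{U}(N)\,A\,\mathrm{U}(N)$ for a torus $A$. The diagonal torus $\Theta$ of $\mathrm{U}(N)$ is maximal in $G$, so $A$ lies in a conjugate of $\Theta$.

Let $\Theta_0=\Theta\cap\SU(N)$, and let $w\in G$ represent the element of the Weyl group that changes the signs of two coordinates. The Lie algebras of $\Theta_0$ and $w\Theta_0w^{-1}$ are distinct hyperplanes in that of $\Theta$. Hence $\Theta=\Theta_0\cdot w\Theta_0w^{-1}$, and
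\[
\mathrm{U}(N)=\SU(N)\,\Theta\subset\SU(N)\cdot w\,\SU(N)\,w^{-1}.
\]
It follows that $G$ is a product of six conjugates of $\SU(N)$. Let $S'$ be the union of the six corresponding conjugates of $S$. By Lemma~\ref{lcontrol}(1), $d(G)$ is at most an absolute constant times $d(S')$. By Lemma~\ref{lcontrol}(2), $\lambda(G,S')$ is bounded below independently of $N$. We may take $k_1=6(k_0+2)$.
\end{proof}

This gives the main theorem of the section.

\begin{theorem}\label{tlie}
There is $\varepsilon>0$ such that every compact simple Lie group contains a pair with spectral gap at least $\varepsilon$.
\end{theorem}
\begin{proof}
Put $L_*=L_{k_1}$. Again there are two cases.

\medskip
\noindent\underline{Large rank}: Suppose $G$ is locally isomorphic to $G(V)$, where $V$ has type (d) and dimension $n\geq4L_*$. Let $m\geq4$ be the largest power of two with $m\leq n/L_*$, and let $L=\lfloor n/m\rfloor$. Then $L_*\leq L<2L_*$. Write $V=V_1\oplus\cdots\oplus V_L\oplus Y$ with $\dim V_i=m$ and $\dim Y<m$. This is a block decomposition, and $\dim W=4m\geq16$ is a power of two.

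By Proposition~\ref{pbounded}, $G(W)$ contains $k_1$ elements with gap at least $\lambda_1$. They are commutators by Theorem~\ref{tore}. So Proposition~\ref{ppack} gives a pair in $G(V)$ with gap at least
\[
\varepsilon'=\frac{\lambda_1}{36k_1(2L_*)^24^{2L_*}}.
\]
Project this pair to the adjoint group and lift it to $G$. By Lemma~\ref{lcentre}, the resulting pair has gap at least $\varepsilon'/8$.

\medskip
\noindent\underline{Bounded rank}: Only finitely many compact simple Lie groups remain. Each contains a pair with positive gap, by Theorem~\ref{tbds} and the remark following Theorem~\ref{tore}.
\end{proof}

\begin{proof}[Proof of Corollary B]
For (1), take the pair of Theorem~\ref{tlie} in $\SO(n+1)$ if $n\neq3$, and in $\SU(2)$ if $n=3$. The group acts transitively on $S^n$ by rotations, so the invariant vectors of $L^2(S^n)$ are the constants. Apply~\eqref{egap} to the indicator function of $A$.

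For (2), take the pair in $\SU(n)$, and let $\pi(g)=g^{\otimes t}\otimes\bar g^{\otimes t}$. The first integral is $1-\Delta/8$, where $\Delta=\sum_i(2-\pi(g_i)-\pi(g_i)^{-1})$. The second is the projection onto the invariant vectors. The operator $\Delta$ vanishes on these vectors, and by~\eqref{egap} it satisfies $\varepsilon\leq\Delta\leq8$ on their orthogonal complement.
\end{proof}

\end{document}
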